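\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conjecture}[thm]{Conjecture}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbf{R}}
\newcommand{\T}{\mathbf{T}_L}
\newcommand{\E}{\mathbf{E}}
\newcommand{\Ex}{\mathrm{E}}
\newcommand{\dif}{\mathrm{d}}
\newcommand{\Dif}{\mathrm{D}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\eps}{\varepsilon}
\newcommand{\sE}{\mathscr{E}}
\newcommand{\sI}{\mathscr{I}}
\newcommand{\sD}{\mathscr{D}}
\newcommand{\cH}{\mathcal{H}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\KL}{KL}
\DeclareMathOperator{\MI}{I}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\tr}{tr}

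\begin{document}

\title[The thermal phase of an elastic manifold]{The thermal phase of an elastic manifold in a random potential}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Elastic manifold, membrane model, weak disorder, sharp phase transition}
\subjclass[2020]{60K35, 60K37, 82B44}

\begin{abstract}
A $d$-dimensional elastic manifold with $n$ transverse components in a random potential is the basic model of pinning by impurities. Physicists have long predicted that a manifold with thermal roughness exponent $H>0$ has a phase in which the disorder is invisible at large scales if and only if $nH>d$. This is well understood for directed polymers, whose partition function is a martingale, but it has remained open for membranes and for lines with long-range elasticity. We prove the prediction, including the marginal case $nH=d$, for the elastic energy $(-\Delta)^s$ with $d/2<s\le2$ and a short-range Gaussian potential. We also prove that the transition is sharp. Below the disorder strength at which the quenched and annealed free energies separate, the quenched scaling limit as the confining mass is removed is the Gaussian field of the pure model. Above it, the manifold is pinned on the microscopic scale.
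\end{abstract}

\maketitle

\section{Introduction}

\subsection{Main results}
The subject of this paper is the \emph{elastic manifold in a random potential}. This is the Gibbs measure on maps $\phi:\R^d\to\R^n$ with the formal energy
\begin{equation}\label{eq:formal}
\int\Bigl(\frac12|(-\Delta)^{s/2}\phi(x)|^2+\frac{m^{2s}}2|\phi(x)|^2-\sqrt\theta\,\eta(x,\phi(x))\Bigr)\,\dif x,
\end{equation}
where $\eta$ is a random potential with short-range correlations and $\theta\ge0$ is its strength. The mass $m>0$ cuts off fluctuations at the length $1/m$ and will be sent to zero. The case $s=1$ describes a manifold under tension, $s=2$ a membrane or line governed by its bending rigidity, and non-integer $s$ long-range elasticity. We assume throughout that
\[
d/2<s\le2,\qquad\text{and we put}\qquad H=s-d/2>0.
\]
When $\theta=0$, the manifold wanders a distance $\ell^H$ over a length $\ell$.

In a region of side $\ell$, two independent copies of the pure manifold touch on a set of expected volume $\ell^{d-nH}$. This count leads to a standard prediction of the physics literature; see \cite{HH89} and \cite[Section~3.1.1]{NS00} for $s=1$, and \cite[Section~I.2.3]{Thi17} for general $s$. If $nH>d$, there should be a transition from a \emph{thermal} phase, in which the disorder disappears at large scales, to a \emph{pinned} phase. If $nH\le d$, any amount of disorder should pin the manifold. We prove both statements, and we show that no third phase lies between the two.

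We first give meaning to \eqref{eq:formal}. Let $\T=(\mathbf Z/L\mathbf Z)^d$, let $V=L^d$, and let $\Delta$ be the nearest-neighbor Laplacian on $\T$. For $m\in(0,1]$ set
\[
Q=(-\Delta)^s+m^{2s},\qquad G=Q^{-1}.
\]
The pure model is the law $\mathbb P$ (with expectation $\mathbb E$) of a field $\phi:\T\to\R^n$ whose components are independent and centered Gaussian with covariance $G$. Fix a smooth, even, nonnegative function $\rho$ on $\R^n$, supported in the ball of radius $1/2$, with $\|\rho\|_{L^2}=1$. Let $W$ be a white noise on $\T\times\R^n$, with law $\mathbf P$ and expectation $\E$, and let $\eta(x,y)=\int\rho(y-z)W(x,\dif z)$. Define
\[
\sE[W,\phi]=\exp\Bigl\{\sqrt\theta\sum_{x\in\T}\eta(x,\phi_x)-\frac{\theta V}2\Bigr\},\qquad Z=Z(W)=\mathbb E\,\sE[W,\phi].
\]
The quenched Gibbs average is $\langle F\rangle=Z^{-1}\mathbb E[F(\phi)\sE[W,\phi]]$. Since $\E Z=1$, the gap between the annealed and quenched free energies is measured by
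\begin{equation}\label{eq:fdef}
f_{L,m}(\theta)=-\frac1V\E\log Z,\qquad f_m=\limsup_{L\to\infty}f_{L,m},\qquad f=\lim_{m\downarrow0}f_m.
\end{equation}
By Lemma~\ref{lem:derivs} below, the last limit exists, and $f$ is continuous and nondecreasing with $f(0)=0$. The critical point is
\[
\theta_c=\sup\{\theta\ge0:f(\theta)=0\}.
\]
Our first theorem identifies the critical codimension.

\begin{thm}\label{thm:codim}
The critical point $\theta_c$ is finite, and it is positive if and only if $nH>d$.
\end{thm}

For example, $\theta_c>0$ for a two-dimensional membrane exactly when $n\ge3$, for a three-dimensional membrane exactly when $n\ge7$, and for a line exactly when $n>2/(2s-1)$.

The vanishing of $f$ is a weak piece of information, since it concerns only the leading exponential order of $Z$. Our main theorem says that it nevertheless determines the scaling limit, all the way up to the critical point. Let $\phi^m(x)=m^H\phi_{\lfloor x/m\rfloor}$ for $x\in\R^d$. The scaling limit of the pure model is the field $\Phi:\R^d\to\R^n$ whose components are independent and centered Gaussian with covariance
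\begin{equation}\label{eq:limitcov}
\int_{\R^d}\frac{\e^{\mathrm ik\cdot(x-x')}}{|k|^{2s}+1}\,\frac{\dif k}{(2\pi)^d}.
\end{equation}

\begin{thm}\label{thm:thermal}
Suppose that $nH>d$. There is a constant $C$ so that for all $\theta\in[0,\theta_c)$ and $m\in(0,1/\e]$,
\begin{equation}\label{eq:mean}
\limsup_{L\to\infty}m^{2H}\E|\langle\phi_0\rangle|^2\le\frac{C}{(\theta_c-\theta)|\log m|^{1/4}}.
\end{equation}
For every $\theta\in[0,\theta_c)$, all $x_1,\dots,x_j\in\R^d$ and every bounded continuous $F$,
\begin{equation}\label{eq:clt}
\lim_{m\downarrow0}\limsup_{L\to\infty}\E\Bigl|\bigl\langle F\bigl((\phi^m(x_i))_{i\le j}\bigr)\bigr\rangle-\Ex F\bigl((\Phi(x_i))_{i\le j}\bigr)\Bigr|=0.
\end{equation}
At $\theta=\theta_c$, the left side of \eqref{eq:mean} is at most $C$.
\end{thm}

\begin{rem}
We will see that $\E\langle|\phi_0|^2\rangle=\mathbb E|\phi_0|^2+\E|\langle\phi_0\rangle|^2$, and that the first term is of order $m^{-2H}$. So for $\theta<\theta_c$ the mean square displacement is asymptotic to that of the pure model, and at $\theta_c$ the roughness exponent is still $H$.
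\end{rem}

\begin{rem}
We take $L\to\infty$ first and then $m\to0$, as in \cite{MP91,BK26}. For any fixed $m,\theta>0$ one has $f_m(\theta)>0$, so Theorem~\ref{thm:thermal} concerns a regime in which $Z$ is exponentially small compared with its mean. We do not need to know that $f_{L,m}$ converges as $L\to\infty$. Replacing $\limsup$ by $\liminf$ in \eqref{eq:fdef} does not change $\theta_c$; see \eqref{eq:fg}.
\end{rem}

The third theorem describes the other side of the transition.

\begin{thm}\label{thm:pinned}
There are constants $c,C>0$ so that, for all $\theta>\theta_c$ and $m\in(0,1]$,
\begin{equation}\label{eq:atom}
\liminf_{L\to\infty}\E\sup_{y\in\R^n}\bigl\langle\mathbf 1\{|\phi_0-y|\le1\}\bigr\rangle\ge c\,\frac{f(\theta)^2}{\theta^2}>0.
\end{equation}
In particular, \eqref{eq:clt} fails for some $F$. If $nH<d$, then moreover
\begin{equation}\label{eq:order}
c\,\theta^{d/(d-nH)}\le f(\theta)\le C\theta^{d/(d-nH)}\qquad\text{for }0<\theta\le c,
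\end{equation}
and for all $\theta>0$ and $L\ge1/m$,
\begin{equation}\label{eq:flory}
\E\langle|\phi_0|^2\rangle\ge c\,\theta^{2/(4+n)}m^{-2\zeta},\qquad\text{where }\zeta=\frac{4s-d}{4+n}>H.
\end{equation}
\end{thm}

We do not determine the roughness exponent of the pinned phase. Nor do we identify the scaling limit at the single point $\theta=\theta_c$. The example of directed polymers \cite{JL24} suggests the following answer.

\begin{conjecture}
The convergence \eqref{eq:clt} holds at $\theta=\theta_c$.
\end{conjecture}

\subsection{Comparison with the literature}
The case $d=s=1$ is the directed polymer, and its lattice version has a mature theory. Diffusivity for $n\ge3$ and small disorder goes back to \cite{IS88,Bol89}. Comets and Yoshida \cite{CY06} extended it to the whole range in which the partition function martingale has a positive limit. That this range ends exactly where the free energies separate was a long-standing conjecture, which Junk and Lacoin \cite{JL24,JL25} have proved. A free energy gap for all $\theta>0$ was shown in \cite{CV06} for $n=1$ and in \cite{Lac10} for the marginal case $n=2$. The equivalence between a gap and a positive overlap is due to \cite{CH02,CSY03}.

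These works rely on the Markov property of the reference path and on the resulting martingale. They allow general random walks in \cite{JL25}, but not paths with memory or fields indexed by $\mathbf Z^d$ with $d\ge2$. When $d=s=1$, our theorems give a different route to the same picture for a polymer confined by a mass. The cases of real interest here are those with $d\ge2$ or non-integer $s$. In those cases we know of no earlier proof, at finite $n$, that a thermal phase exists, that it is absent at $nH=d$, or that the transition is sharp.

Rigorous work on manifolds has dealt with two other regimes. Dembin, Elboim, Hadas and Peled \cite{DEHP24} study $s=1$ at zero temperature. They prove scaling relations and bounds on the roughness, among them the Flory lower bound $(4-d)/(4+n)$ for $d\le3$. Our \eqref{eq:flory} is a positive temperature version of that bound; see \cite{BTV08} for polymers. Ben Arous, Bourgade and McKenna \cite{BBM24} and Ben Arous and Kivimae \cite{BK26} treat the limit $n\to\infty$ introduced by M\'ezard and Parisi \cite{MP91}. In that limit, \cite{BK26} establishes diffusivity of the polymer throughout the replica symmetric phase. Physical predictions specific to $s=2$ can be found in \cite{BL99,BK13}.

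Several of our tools are borrowed. The tilt symmetry comes from physics \cite{SVBO88} and is the main identity of \cite{DEHP24}. Size-biasing was applied to polymers in \cite{Bir04}. Chatterjee and Dunlap \cite{CD20} bound the fluctuations of a log-partition function by the quenched overlap through the Malliavin derivative, and study quenched averages by differentiating in $\theta$. We use both devices, together with the hypercontractive improvement of the Poincar\'e inequality \cite{Tal94,BKS03,Cha14}. Further sources are credited where they are used.

\subsection{Proof strategy}
The tilt symmetry reduces \eqref{eq:clt} to the bound \eqref{eq:mean} on the thermal mean. That bound is in turn equivalent to an estimate of the form $f_m=o(m^d)$: the free energy gap in one correlation volume should tend to zero.

The first step is to show that $f=0$ implies $f_m\le Cm^d$. For this we pass to the size-biased free energy $\E Z\log Z$, which can be read as an amount of information. Switching on the mass is the same as revealing a noisy copy of $\phi$, and such a copy carries only $O(1)$ information per correlation volume. The logarithmic Sobolev and transportation inequalities, applied jointly in the field and the noise, let us move between the size-biased and quenched quantities.

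The second step improves $O(m^d)$ to $o(m^d)$. We prove that, when $nH>d$,
\begin{equation}\label{eq:introdiff}
\bigl(m^{1-d}\,\partial_mf_{L,m}\bigr)^2\le\frac{C\theta}{|\log m|}\bigl(1+m^{-d}\,\partial_\theta f_{L,m}\bigr).
\end{equation}
By the first step, the integral of the right side over $[0,\theta_c]$ tends to zero with $m$. The logarithm in \eqref{eq:introdiff} comes from hypercontractivity. To obtain it we need an anticoncentration bound for $\phi_x$ that holds at every disorder strength when only the noise near $x$ is averaged.

The delicate case of Theorem~\ref{thm:codim} is $nH=d$. There we couple two copies of the pure manifold so that they meet at one hidden random point in each correlation volume. The entropy of the hidden point cancels the cost of the meeting to leading order, while the overlap that it produces diverges.

\subsection{Organization of the paper}
Section~\ref{sec:tilt} explains the tilt symmetry, and Section~\ref{sec:gauss} states the Gaussian inequalities that we need. Section~\ref{sec:prelim} collects derivative formulas and estimates for the pure model. The size-biased free energy is studied in Section~\ref{sec:biased}, and Theorem~\ref{thm:codim} is proved in Section~\ref{sec:codim}. We establish \eqref{eq:introdiff} in Section~\ref{sec:diff} and deduce Theorem~\ref{thm:thermal} in Section~\ref{sec:thermal}. Theorem~\ref{thm:pinned} is proved in Section~\ref{sec:pinned}. The routine proofs of the lemmas of Section~\ref{sec:prelim} are postponed to Section~\ref{sec:tech}.

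\section{The tilt symmetry}\label{sec:tilt}

From now on $L\ge1/m$ and $\mu=m^{2s}$. The letters $c$ and $C$ stand for positive constants that depend only on $d,n,s,\rho$, and $\asymp$ means equality up to such constants. We write $\Ex$ for expectations over auxiliary random variables. By Jensen's inequality, $Z$ and $Z^{-1}$ have moments of all orders. This justifies the differentiations under $\E$ and the Gaussian integrations by parts below.

For $x\in\T$, let $|x|$ be the $\ell^\infty$ distance to the origin. For fields on $\T$, put $(\phi,\psi)=\sum_x\phi_x\cdot\psi_x$ and $\|\psi\|_Q^2=(\psi,Q\psi)$. Let $R=\rho*\rho$, so that $0\le R\le R(0)=1$ and $R$ is supported in the unit ball. Let $\cH=L^2(\T\times\R^n)$, and define $\rho_\phi\in\cH$ by $\rho_\phi(x,y)=\rho(\phi_x-y)$. Then $\sE[W,\phi]=\exp\{\sqrt\theta\,W(\rho_\phi)-\theta V/2\}$, and the overlap of two fields is
\[
\sI[\phi,\phi']=(\rho_\phi,\rho_{\phi'})_\cH=\sum_xR(\phi_x-\phi'_x).
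\]
We realize $W$ as a random distribution, so that $\sE[W,\phi]$ is defined for all $\phi$ at once. Inside $\langle\cdot\rangle$, the fields $\phi,\phi',\phi''$ are independent samples from the Gibbs measure. Put
\[
M=\langle\phi\rangle,\qquad u_{x,y}=\langle\rho(\phi_x-y)\rangle,\qquad\sigma^2=G(0,0).
\]
Two quantities will be central:
\[
w=\E|M_x|^2,\qquad q=\E\langle R(\phi_x-\phi'_x)\rangle=\int\E u_{x,y}^2\,\dif y.
\]
Neither depends on $x$.

For a deterministic $\psi:\T\to\R^n$, let $\tau_\psi W(x,y)=W(x,y+\psi_x)$. The map $\tau_\psi$ preserves the law of $W$, and $\sE[\tau_\psi W,\phi]=\sE[W,\phi+\psi]$. A change of variables in the Gaussian integral over $\phi$ gives, for $F\ge0$,
\begin{equation}\label{eq:tilt}
\mathbb E\bigl[F(\phi)\sE[\tau_\psi W,\phi]\bigr]=\mathbb E\bigl[F(\phi-\psi)\,\e^{(\phi,Q\psi)-\frac12\|\psi\|_Q^2}\sE[W,\phi]\bigr].
\end{equation}
Thus the stationary process $h(t)=\log Z(\tau_{t\psi}W)$, $t\in\R$, satisfies
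\begin{equation}\label{eq:h}
h(t)-h(0)=\log\langle\e^{t(\phi,Q\psi)}\rangle-\tfrac12t^2\|\psi\|_Q^2.
\end{equation}
Since $(\tau_{t\psi})_{t\in\R}$ is a group, it follows that
\begin{equation}\label{eq:hprime}
h'(t)=(M(\tau_{t\psi}W),Q\psi),\qquad h''(t)\ge-\|\psi\|_Q^2.
\end{equation}

\begin{lem}\label{lem:laplace}
We have $\E\langle|\phi_0|^2\rangle=n\sigma^2+w$. Also, for every $b:\T\to\R^n$,
\[
\E\bigl|\log\langle\e^{(b,\phi)}\rangle-\tfrac12(b,Gb)\bigr|\le w^{1/2}\sum_x|b_x|.
\]
\end{lem}

\begin{proof}
Take $\psi=Gb$. Since $\E h$ is constant, $\E h''(0)=0$. By \eqref{eq:h}, this says that the expected Gibbs variance of $(b,\phi)$ is $(b,Gb)$, which gives the first claim. For the second, \eqref{eq:hprime} gives $\E|h(1)-h(0)|\le\int_0^1\E|h'(t)|\,\dif t=\E|(M,b)|$.
\end{proof}

\section{Gaussian inequalities}\label{sec:gauss}

We write $\Dif$ for the Malliavin derivative and $\mathbb D^{1,2}$ for its domain in $L^2$; see \cite[Chapter~1]{Nua06}. In our model,
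\begin{equation}\label{eq:DlogZ}
\Dif_{x,y}\log Z=\sqrt\theta\,u_{x,y}.
\end{equation}
The first inequality is a form of Talagrand's $L^1$--$L^2$ bound \cite{Tal94,Cha14}.

\begin{prop}\label{prop:hyper}
Let $F\in\mathbb D^{1,2}$ be a function of a white noise on a measure space $(S,\dif z)$. Then
\[
\Var F\le2\int_0^\infty\e^{-2t}\int_S\|\Dif_zF\|_{L^1}^{2\tanh t}\,\|\Dif_zF\|_{L^2}^{2-2\tanh t}\,\dif z\,\dif t.
\]
\end{prop}

\begin{proof}
Let $P_t$ be the Ornstein--Uhlenbeck semigroup. The chaos expansion gives $\Var F=2\int_0^\infty\e^{-2t}\int\|P_t\Dif_zF\|_{L^2}^2\,\dif z\,\dif t$. By Nelson's theorem \cite[Theorem~1.4.1]{Nua06}, $P_t$ is a contraction from $L^p$ to $L^2$ for $p=1+\e^{-2t}$. Now interpolate between $L^1$ and $L^2$, noting that $2/p-1=\tanh t$.
\end{proof}

We also use Gross's logarithmic Sobolev inequality \cite{Gro75} and Talagrand's transportation inequality \cite{Tal96}, the latter in the infinite-dimensional form of \cite{FU04}. Relative entropy is denoted by $\KL$.

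\begin{prop}\label{prop:lsi}
Let $\Gamma$ be a centered Gaussian measure with Cameron--Martin norm $\|\cdot\|$. Let $\Gamma'=\e^{-F}\Gamma$ be a probability measure, with $F$ and $\e^{-F/2}$ in $\mathbb D^{1,2}$. Then
\[
\KL(\Gamma'\,|\,\Gamma)\le\frac12\int\|\Dif F\|^2\,\dif\Gamma',
\]
and there is a coupling $(\omega,\omega')$ of $\Gamma$ and $\Gamma'$ with $\Ex\|\omega'-\omega\|^2\le2\KL(\Gamma'\,|\,\Gamma)$.
\end{prop}

\section{Preliminary computations}\label{sec:prelim}

The five lemmas of this section are proved in Section~\ref{sec:tech}.

\subsection{Derivatives}
The quantities $q$ and $w$ are, up to a factor, the two partial derivatives of the free energy gap.

\begin{lem}\label{lem:derivs}
We have $\partial_\theta f_{L,m}=q/2\in[0,1/2]$ and $\partial_\mu f_{L,m}=w/2$. Moreover, $n\sigma^2+w$ is nonincreasing in $\mu$.
\end{lem}

The next lemma bounds the elastic energy of the thermal mean by the overlap, under both the original and the size-biased law of the noise.

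\begin{lem}\label{lem:virial}
For $p\in\{0,1\}$ we have $\E[Z^p\|M\|_Q^2]\le C\theta\,\E[Z^p\langle\sI[\phi,\phi']\rangle]$.
\end{lem}

\subsection{Estimates for the pure model}
Let $\widehat\psi(k)=\sum_x\e^{-\mathrm ik\cdot x}\psi_x$, where $k$ ranges over $(2\pi L^{-1}\mathbf Z)^d$ modulo $(2\pi\mathbf Z)^d$, and let $|k|$ be the distance from $k$ to the origin. The symbol of $(-\Delta)^s$ is
\[
a(k)=\Bigl(\sum_{i=1}^d4\sin^2(k_i/2)\Bigr)^s\asymp|k|^{2s}.
\]

\begin{lem}\label{lem:variance}
We have $\sigma^2\asymp m^{-2H}$. If $1\le|x|\le1/m$, then
\[
\mathbb E|\phi_x-\phi_0|^2\le\begin{cases}C|x|^{2H}&\text{if }H<1,\\ C|x|^2\log(2/(m|x|))&\text{if }H=1.\end{cases}
\]
\end{lem}

A compactly supported version of the Green's function will take the place of the Markov property.

\begin{lem}\label{lem:chi}
For each $r\in[1,1/m]$ there is an even function $\chi^r:\T\to\R$, supported in $\{|x|<r\}$, such that
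\[
\widehat{\chi^r}(k)\asymp(|k|+1/r)^{-2s},\qquad\chi^r_0\ge cr^{2H},\qquad\|\chi^r\|_Q^2\le Cr^{2H}.
\]
\end{lem}

\begin{lem}\label{lem:second}
Let $S(m)=\sum|x|^{-nH}$, the sum being over $x\in\mathbf Z^d$ with $1\le|x|\le1/m$. There is a constant $c_0>0$ such that $\log\E Z^2\le C\theta Vm^{nH}$ whenever $\theta S(m)\le c_0$.
\end{lem}

\section{The size-biased free energy}\label{sec:biased}

For a probability measure $\nu$ on fields, let
\[
Z_\nu=\int\sE[W,\phi]\,\nu(\dif\phi),\qquad\sD(\nu)=\E[Z_\nu\log Z_\nu]\in[0,\theta V/2].
\]
By the Cameron--Martin theorem, $Z_\nu\mathbf P$ is the law of $W+\sqrt\theta\rho_\phi$, where $\phi$ has law $\nu$ and is independent of $W$. The size-biased counterparts of $f_{L,m}$ and $q$ are
\[
g_{L,m}(\theta)=V^{-1}\sD(\mathbb P),\qquad q^*(\theta)=\E[Z\langle R(\phi_0-\phi_0')\rangle]\le1.
\]

\begin{lem}\label{lem:drift}
The function $q^*$ is nondecreasing, and $g_{L,m}(\theta)=\frac12\int_0^\theta q^*(\theta')\,\dif\theta'$. Moreover, for every $\nu$ and every $U\in L^1(\nu)$,
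\begin{equation}\label{eq:reverse}
\E\log\int\e^{U(\phi)}\sE[W,\phi]\,\nu(\dif\phi)\ge\int U\,\dif\nu-\sD(\nu).
\end{equation}
In particular, $f_{L,m}\le g_{L,m}$.
\end{lem}

The first statement is Duncan's formula \cite{Dun70}. The case $U=0$ of \eqref{eq:reverse} also follows from a convexity theorem of Chen \cite{Che23}. Our proof uses the drift of F\"ollmer \cite{Fol86}.

\begin{proof}
Let $\phi$ have law $\nu$, let $X=\sqrt\theta\rho_\phi$, and let $(W_t)$ be an independent cylindrical Brownian motion on $\cH$. Let $(\mathcal F_t)$ be the filtration of $Y_t=W_t+tX$. By Bayes' rule, the conditional law of $\phi$ given $\mathcal F_t$ is
\[
\nu_t(\dif\phi')=Z_t^{-1}\exp\{\sqrt\theta\,Y_t(\rho_{\phi'})-t\theta V/2\}\,\nu(\dif\phi'),
\]
where $Z_t$ is the normalizing constant. The process $X_t=\Ex[X\,|\,\mathcal F_t]$ is a bounded martingale in $\cH$. By L\'evy's characterization, $\widetilde W_t=Y_t-\int_0^tX_r\,\dif r$ is a cylindrical Brownian motion. It\^o's formula gives $\dif\log Z_t=(X_t,\dif\widetilde W_t)_\cH+\frac12\|X_t\|_\cH^2\,\dif t$, and so
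\begin{equation}\label{eq:duncan}
\sD(\nu)=\Ex\log Z_1=\frac12\int_0^1\Ex\|X_t\|_\cH^2\,\dif t.
\end{equation}
If $\nu=\mathbb P$, then $t^{-1/2}Y_t$ has the size-biased law with parameter $t\theta$, and $\nu_t$ is the corresponding Gibbs measure. Hence $\Ex\|X_t\|_\cH^2=\theta Vq^*(t\theta)$. The left side is nondecreasing in $t$, which proves the first statement.

For \eqref{eq:reverse}, use $\widetilde W_1$ as the white noise. With $A=\int_0^1X_t\,\dif t$, Jensen's inequality gives
\begin{align*}
\log\int\e^U\sE[\widetilde W_1,\cdot\,]\,\dif\nu
&=\log Z_1+\log\int\e^{U(\phi')-\sqrt\theta(A,\rho_{\phi'})_\cH}\,\nu_1(\dif\phi')\\
&\ge\log Z_1+\int U\,\dif\nu_1-(A,X_1)_\cH.
\end{align*}
By \eqref{eq:duncan} and the martingale property, the three terms on the right have expectations $\sD(\nu)$, $\int U\,\dif\nu$ and $-2\sD(\nu)$.
\end{proof}

Write $\MI(\cdot\,;\cdot)$ for mutual information.

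\begin{lem}\label{lem:info}
Let $\phi$ have law $\nu$, and let $\nu_b$ be its conditional law given a random variable $b$. Then $0\le\Ex\sD(\nu_b)-\sD(\nu)\le\MI(b;\phi)$.
\end{lem}

\begin{proof}
Let $Y=W+\sqrt\theta\rho_\phi$, with $W$ independent of $(b,\phi)$. The middle expression equals $\Ex\log(Z_{\nu_b}(Y)/Z_\nu(Y))=\MI(b;Y)$. Now apply the data processing inequality.
\end{proof}

This lemma limits the effect of the mass, uniformly in the disorder strength.

\begin{prop}\label{prop:finitesize}
The limits $g_m=\lim_{L\to\infty}g_{L,m}$ and $g=\lim_{m\downarrow0}g_m$ exist. There is a constant $C_0$ so that, for all $\theta\ge0$ and $m\in(0,1]$,
\[
g(\theta)\le g_m(\theta)\le g(\theta)+C_0m^d.
\]
\end{prop}

\begin{proof}
For a positive definite matrix $Q_1$ on $\T$, let $\sD(Q_1)$ be the value of $\sD$ on the centered Gaussian law whose components are independent with covariance $Q_1^{-1}$. Suppose that $Q_1\le Q_2$. A field with covariance $Q_1^{-1}$ is the sum of a field with covariance $Q_2^{-1}$ and an independent Gaussian field $b$. Translating $\nu$ by $b$ does not change $\sD(\nu)$, since $\tau_b$ preserves $\mathbf P$. So Lemma~\ref{lem:info} gives
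\begin{equation}\label{eq:logdet}
0\le\sD(Q_2)-\sD(Q_1)\le\frac n2\log\frac{\det Q_2}{\det Q_1}.
\end{equation}

We first show that $g_{L,m}$ converges. If $Q'\ge\mu$, then $Q+(Q'-Q)_+$ dominates both $Q$ and $Q'$. Applying \eqref{eq:logdet} twice, with the bound $\log\det\le\tr(\,\cdot\,-1)$, gives
\[
|\sD(Q)-\sD(Q')|\le\frac n{2\mu}\tr|Q-Q'|.
\]
Divide $\T$ into $\lfloor L/\ell\rfloor^d$ boxes of side $\ell$ and a remainder. Let $Q'$ be block diagonal, equal on each box to the matrix $Q$ of the torus of side $\ell$, and equal to $\mu$ on the remainder. As $\sD$ is additive over independent blocks, $V^{-1}\sD(Q')\to g_{\ell,m}$ when $L\to\infty$. Replacing $a$ by an even trigonometric polynomial $\tilde a$ changes $Q$ and $Q'$ by at most $\|a-\tilde a\|_\infty$ in operator norm. After this replacement, $Q-Q'$ has bounded norm and rank at most $C(\tilde a)V(1/\ell+\ell/L)$. Since $\|a-\tilde a\|_\infty$ can be made arbitrarily small, we get $\lim_{\ell\to\infty}\limsup_{L\to\infty}|g_{L,m}-g_{\ell,m}|=0$. Thus $g_m$ exists.

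For $m'<m$, we now divide \eqref{eq:logdet} by $V$ and let $L\to\infty$:
\begin{align*}
0\le g_m-g_{m'}&\le\frac n2\int_{[-\pi,\pi]^d}\log\frac{a(k)+m^{2s}}{a(k)+(m')^{2s}}\,\frac{\dif k}{(2\pi)^d}\\
&\le C\int_{\R^d}\log\Bigl(1+\frac{Cm^{2s}}{|k|^{2s}}\Bigr)\,\dif k.
\end{align*}
The last integral is finite because $2s>d$, and by scaling it is a multiple of $m^d$. Let $m'\downarrow0$.
\end{proof}

We have seen that $f_{L,m}\le g_{L,m}$. The next proposition supplies a converse.

\begin{prop}\label{prop:compare}
We have $f_{L,m}\le C\theta q$ and $g_{L,m}^2\le C\theta q^*f_{L,m}$.
\end{prop}

\begin{proof}
Consider the Gaussian measure $\Gamma=\mathbb P\otimes\mathbf P$, whose Cameron--Martin norm is given by $\|(\psi,v)\|^2=\|\psi\|_Q^2+\|v\|_\cH^2$. Let $\rho_0$ be $\rho_\phi$ for the zero field, and set
\[
Y=\tau_{-\phi}(W+\sqrt\theta\rho_0)=\tau_{-\phi}W+\sqrt\theta\rho_\phi,\qquad F(\phi,W)=\log Z(Y).
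\]
Under $\Gamma$, the noise $Y$ has law $Z\mathbf P$. So $\Gamma'=\e^{-F}\Gamma$ is a probability measure under which $Y$ has law $\mathbf P$, and
\[
\int F\,\dif\Gamma=Vg_{L,m},\qquad\KL(\Gamma'\,|\,\Gamma)=-\int F\,\dif\Gamma'=Vf_{L,m}.
\]
By \eqref{eq:tilt},
\begin{equation}\label{eq:semiconvex}
F(\phi,W)+\tfrac12\|\phi\|_Q^2=\log\int\e^{-(\phi',Q\phi)}\sE[W+\sqrt\theta\rho_0,\phi']\,\mathbb P(\dif\phi').
\end{equation}
Under the normalized measure on the right, $\phi+\phi'$ has the Gibbs law in the environment $Y$. Differentiating \eqref{eq:semiconvex} therefore gives
\[
\|\Dif F\|^2=\|M\|_Q^2+\theta\langle\sI[\phi',\phi'']\rangle,
\]
with both Gibbs averages taken in the environment $Y$. The variables $\e^{\pm F}$ and $\|\Dif F\|$ have all moments, so Proposition~\ref{prop:lsi} applies. By Lemma~\ref{lem:virial},
\[
\int\|\Dif F\|^2\,\dif\Gamma'\le C\theta Vq,\qquad\int\|\Dif F\|^2\,\dif\Gamma\le C\theta Vq^*.
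\]
The first claim is now the logarithmic Sobolev inequality.

The integrand in \eqref{eq:semiconvex} is the exponential of an affine function of $\omega=(\phi,W)$. So Jensen's inequality gives
\[
F(\omega')\ge F(\omega)-\|\Dif F(\omega)\|\,\|\omega'-\omega\|-\tfrac12\|\omega'-\omega\|^2.
\]
Averaging over the coupling of Proposition~\ref{prop:lsi}, we obtain
\[
-Vf_{L,m}\ge Vg_{L,m}-(C\theta Vq^*)^{1/2}(2Vf_{L,m})^{1/2}-Vf_{L,m},
\]
which is the second claim.
\end{proof}

Since $q^*\le1$, the results of this section show that for $\theta>0$,
\begin{equation}\label{eq:fg}
c\,g_m^2/\theta\le\liminf_{L\to\infty}f_{L,m}\le f_m\le g_m.
\end{equation}
Together with Proposition~\ref{prop:finitesize} and the continuity of $f$, this gives a finite-size criterion.

\begin{cor}\label{cor:criterion}
If $\theta\le\theta_c$, then $f_m(\theta)\le g_m(\theta)\le C_0m^d$ for all $m\in(0,1]$.
\end{cor}

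\section{The critical codimension}\label{sec:codim}

We will use twice that if $\xi$ is a centered Gaussian vector in $\R^n$ with covariance $2v$ times the identity, then
\begin{equation}\label{eq:smallball}
\Ex\e^{-|\xi|^2}\le(1+v)^{-n/2}\le C\,\Ex R(\xi).
\end{equation}
By Lemma~\ref{lem:variance}, this gives $q^*(0)\ge cm^{nH}$. Also $\E Z\log Z\le\log\E Z^2$ by Jensen's inequality. So Lemmas~\ref{lem:drift} and~\ref{lem:second} yield
\begin{equation}\label{eq:gbounds}
g_m(\theta)\ge c\theta m^{nH}\quad\text{always},\qquad g_m(\theta)\le C\theta m^{nH}\quad\text{if }\theta S(m)\le c_0.
\end{equation}
When $nH=d$ the lower bound is too weak, and we use the following one instead.

\begin{lem}\label{lem:coupling}
If $(\phi,\phi')$ is any coupling of $\mathbb P$ with itself, then
\[
Vg_{L,m}\ge\frac\theta2\,\Ex\sI[\phi,\phi']-\MI(\phi;\phi').
\]
\end{lem}

\begin{proof}
We may assume that $\MI(\phi;\phi')<\infty$. Let $p$ be the density of the coupling with respect to $\mathbb P\otimes\mathbb P$, and let $\nu_\phi=p(\phi,\cdot)\,\mathbb P$. Then
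\[
Z(W+\sqrt\theta\rho_\phi)=\int\e^{\theta\sI[\phi,\cdot]}\sE[W,\cdot\,]\,\dif\mathbb P\ge\int\e^{\theta\sI[\phi,\cdot]-\log p(\phi,\cdot)}\sE[W,\cdot\,]\,\dif\nu_\phi.
\]
Take logarithms, apply \eqref{eq:reverse} for fixed $\phi$, and average over $\phi$. The result is
\[
Vg_{L,m}\ge\theta\,\Ex\sI[\phi,\phi']-\MI(\phi;\phi')-\Ex\sD(\nu_\phi).
\]
By Lemma~\ref{lem:info}, $\Ex\sD(\nu_\phi)\le Vg_{L,m}+\MI(\phi;\phi')$.
\end{proof}

\begin{prop}\label{prop:marginal}
If $nH=d$ and $\theta>0$, then $\ell^dg_{1/\ell}(\theta)\to\infty$ as the integer $\ell$ tends to infinity.
\end{prop}

\begin{proof}
Let $m=1/\ell$, and let $B_1,\dots,B_J$ be disjoint boxes of side $\ell$ in $\T$, where $J=\lfloor L/\ell\rfloor^d$. Sample independently a field $\phi$ with law $\mathbb P$, uniform points $x_j\in B_j$, and standard Gaussian vectors $\xi_j\in\R^n$. Put $y_j=\phi_{x_j}+\xi_j$, $\mathbf x=(x_j)$ and $\mathbf y=(y_j)$. Let $\phi'$ be a conditionally independent copy of $\phi$ given $(\mathbf x,\mathbf y)$. Each of $\phi$ and $\phi'$ has law $\mathbb P$ and is independent of $\mathbf x$. Set
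\[
K=J^{-1}\Ex\sI[\phi,\phi'].
\]

We first show that $K$ is large. Given $\mathbf x$, the vector $\phi_x-\phi'_x$ is centered Gaussian with covariance $2v_x$ times the identity, where $v_x$ is the conditional variance of a component of $\phi_x$ given $(\mathbf x,\mathbf y)$. Using $y_j$ to predict $\phi_x$ shows that
\[
v_x\le1+n^{-1}\mathbb E|\phi_x-\phi_{x_j}|^2,
\]
where $x_j$ is held fixed in the expectation. Since $nH=d$ and $s\le2$, either $H<1$, or $H=1$ and $n=d\le2$. In both cases Lemma~\ref{lem:variance} gives
\[
(1+v_x)^{-n/2}\ge\frac{c}{r^d\log(2\ell/r)}\qquad\text{if }1\le r=|x-x_j|\le\frac{\ell-1}2.
\]
For each such integer $r$, the box $B_j$ contains at least $r^{d-1}$ points at distance $r$ from $x_j$. So by \eqref{eq:smallball},
\begin{equation}\label{eq:Klarge}
K\ge c\sum_{1\le r\le(\ell-1)/2}\frac1{r\log(2\ell/r)}.
\end{equation}
The right side does not depend on $L$, and it diverges like $\log\log\ell$.

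Next we bound the mutual information. Let $\Ent$ denote Shannon entropy. Expanding $\MI(\phi;(\phi',\mathbf x))$ by the chain rule in both orders, and using the independence noted above, we get
\[
\MI(\phi;\phi')=\MI(\phi;\phi'\,|\,\mathbf x)-Jd\log\ell+\Ent(\mathbf x\,|\,\phi,\phi').
\]
By the data processing and Hadamard inequalities, and because $nH=d$,
\[
\MI(\phi;\phi'\,|\,\mathbf x)\le\MI(\phi;\mathbf y\,|\,\mathbf x)\le\frac{Jn}2\log(1+\sigma^2)\le J(d\log\ell+C).
\]
Let $N_j=\sum_{x\in B_j}\e^{-|\phi_x-\phi'_x|^2}$. Comparing the conditional law of $x_j$ with the probability vector $(\e^{-|\phi_x-\phi'_x|^2}/N_j)_{x\in B_j}$ gives
\[
\Ent(x_j\,|\,\phi,\phi')\le\Ex|\phi_{x_j}-\phi'_{x_j}|^2+\Ex\log N_j\le2n+\log\Ex N_j.
\]
By \eqref{eq:smallball}, $\sum_j\Ex N_j\le CJK$. Subadditivity of entropy and concavity of the logarithm now give $\MI(\phi;\phi')\le J(C+\log K)$. Lemma~\ref{lem:coupling} then yields
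\[
g_{L,m}\ge\frac JV\Bigl(\frac{\theta K}2-\log K-C\Bigr).
\]
Since $J/V\to\ell^{-d}$ as $L\to\infty$, the claim follows from \eqref{eq:Klarge}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:codim}]
If $\theta\le\theta_c$, then Corollary~\ref{cor:criterion} and \eqref{eq:gbounds} give $c\theta m^{nH}\le C_0m^d$ for all $m\in(0,1]$. Taking $m=1$ shows that $\theta_c<\infty$, and letting $m\downarrow0$ shows that $\theta_c=0$ when $nH<d$. When $nH=d$, Proposition~\ref{prop:marginal} and Corollary~\ref{cor:criterion} show that $\theta_c=0$. When $nH>d$, the sums $S(m)$ are bounded. So for small $\theta$ we have $f_m\le g_m\le C\theta m^{nH}$ for all $m$, and hence $f(\theta)=0$.
\end{proof}

\section{The differential inequality}\label{sec:diff}

For $B\subset\T$, let $\E_B$ denote the expectation over the noise on $B\times\R^n$, with the rest of the noise held fixed. We begin with the anticoncentration bound. Its constant does not depend on $\theta$.

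\begin{lem}\label{lem:anti}
Let $r\in[1,1/m]$ and $x\in\T$, and suppose that $B$ contains $\{z:|z-x|<r\}$. Then for every $y\in\R^n$, almost surely, $\E_Bu_{x,y}\le Cr^{-nH}$.
\end{lem}

\begin{proof}
Let $\chi=\chi^r(\cdot-x)/\|\chi^r\|_Q$ and $\kappa=\chi_x$. By Lemma~\ref{lem:chi}, $\chi$ is supported in $B$ and $\kappa\ge cr^H$. Define
\[
X=\sum_z(Q\chi)_z\phi_z\in\R^n,\qquad\Lambda(t)=\log\langle\e^{t\cdot X}\rangle\quad(t\in\R^n).
\]
Almost surely, $\Lambda$ is finite, smooth and convex. Apply \eqref{eq:tilt} with $\psi=\chi t$. Replacing $\phi$ by $\phi-\psi$ turns $X$ into $X-t$ and $\phi_x$ into $\phi_x-\kappa t$. The map $\tau_\psi$ preserves the law of the noise over $B$ and fixes the rest. So for every $T\ge1$ and every $t$,
\[
\E_B\bigl\langle\rho(\phi_x-y)\mathbf 1_{\{|X|\le T\}}\bigr\rangle=\E_B\bigl\langle\rho(\phi_x-\kappa t-y)\mathbf 1_{\{|X-t|\le T\}}\e^{t\cdot X-\Lambda(t)}\bigr\rangle.
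\]
Average this over the ball $|t|\le T$. The integral of $\rho(\phi_x-\kappa t-y)$ over $t\in\R^n$ is $\kappa^{-n}\|\rho\|_{L^1}$, so
\begin{equation}\label{eq:averaged}
\E_B\bigl\langle\rho(\phi_x-y)\mathbf 1_{\{|X|\le T\}}\bigr\rangle\le\frac C{(\kappa T)^n}\E_B\Bigl\langle\mathbf 1_{\{|X|\le2T\}}\sup_{|t|\le T}\e^{t\cdot X-\Lambda(t)}\Bigr\rangle.
\end{equation}

We claim that the last Gibbs average is at most $CT^n$. To see this we use Minty's parametrization of a monotone map \cite{Min62}. For $v\in\R^n$, let $t_v$ minimize $\Lambda(t)+\frac12|t-v|^2$ over $|t|\le T$. Convexity and the first-order condition at $t_v$ give $\Lambda(t)\ge\Lambda(t_v)+(v-t_v)\cdot(t-t_v)$ for $|t|\le T$. Using $\alpha\cdot\beta\le|\alpha+\beta|^2/4$, we find that
\[
\bigl(t\cdot X-\Lambda(t)\bigr)-\bigl(t_v\cdot X-\Lambda(t_v)\bigr)\le(t-t_v)\cdot(X-v+t_v)\le\tfrac14|t+X-v|^2.
\]
Exponentiate, and integrate over $v$ in the unit ball around $t+X$. When $|X|\le2T$, this shows that
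\[
\sup_{|t|\le T}\e^{t\cdot X-\Lambda(t)}\le C\int_{|v|\le3T+1}\e^{t_v\cdot X-\Lambda(t_v)}\,\dif v.
\]
The point $t_v$ depends on the noise but not on $\phi$, so the integrand has Gibbs average $1$. This proves the claim. The left side of \eqref{eq:averaged} is thus at most $C\kappa^{-n}$, and we let $T\to\infty$.
\end{proof}

We can now bound the part of the variance of $\log Z$ that comes from one correlation volume. Let
\[
B=\{x\in\T:|x|<1/m\},\qquad\mathscr V=\E(\log Z-\E_B\log Z)^2.
\]

\begin{lem}\label{lem:localvar}
If $nH>d$ and $m\le1/\e$, then $\mathscr V\le C\theta(1+m^{-d}q)/|\log m|$.
\end{lem}

\begin{proof}
Apply Proposition~\ref{prop:hyper} to the noise over $B$, with the rest of the noise fixed. Then use \eqref{eq:DlogZ}, and H\"older's inequality jointly in $y$ and the rest of the noise. With $\alpha=\tanh t$, the result is
\[
\mathscr V\le2\theta\int_0^\infty\e^{-2t}\sum_{x\in B}p_x^\alpha q^{1-\alpha}\,\dif t,\qquad\text{where }p_x=\int\E(\E_Bu_{x,y})^2\,\dif y.
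\]
Fix $\gamma<1$ so that $\delta=\gamma nH-d>0$, and let $r=m^{-\gamma}$. Suppose that $|x|\le1/m-r$. Since $\int u_{x,y}\,\dif y=\|\rho\|_{L^1}$, Lemma~\ref{lem:anti} gives $p_x\le Cr^{-nH}=Cm^{d+\delta}$, and therefore
\[
p_x^\alpha q^{1-\alpha}\le Cm^{\delta\alpha}(m^d+q).
\]
There are at most $Cm^{-d}$ such points. At the other points of $B$, of which there are at most $Cm^{1-\gamma-d}$, we use $p_x\le q$. Since $\e^{-2t}\,\dif t\le\dif\alpha$, we conclude that
\[
\mathscr V\le C\theta(1+m^{-d}q)\Bigl(\int_0^1m^{\delta\alpha}\,\dif\alpha+m^{1-\gamma}\Bigr)\le\frac{C\theta(1+m^{-d}q)}{|\log m|}.\qedhere
\]
\end{proof}

By Lemma~\ref{lem:derivs}, the following proposition is the inequality \eqref{eq:introdiff}.

\begin{prop}\label{prop:diff}
If $nH>d$ and $m\le1/\e$, then for all $\theta\ge0$,
\[
(m^{2H}w)^2\le\frac{C\theta(1+m^{-d}q)}{|\log m|}.
\]
\end{prop}

\begin{proof}
Let $\psi$ be supported in $B$ with $\|\psi\|_Q=1$, and let $h(t)=\log Z(\tau_{t\psi}W)$. Given the noise outside $B$, all the variables $h(t)$ have the same law. Hence $\|h(t)-h(0)\|_{L^2}\le2\mathscr V^{1/2}$ for every $t$. By \eqref{eq:hprime} we have $h''\ge-1$, so for $t>0$,
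\[
t|h'(0)|\le|h(t)-h(0)|+|h(-t)-h(0)|+t^2/2.
\]
Taking $L^2$ norms and optimizing over $t$ gives
\begin{equation}\label{eq:response}
\E(M,Q\psi)^2=\E h'(0)^2\le8\mathscr V^{1/2}.
\end{equation}

Now let $\chi=\chi^{1/m}$, which is supported in $B$. By Lemma~\ref{lem:chi}, $\widehat{Q\chi}(k)\ge c$ for all $k$. Plancherel's identity then gives $\sum_x|M_x|^2\le C\sum_x|((Q\chi)*M)_x|^2$. Take expectations, use translation invariance, and apply \eqref{eq:response} to each component:
\[
w\le C\,\E\Bigl|\sum_z(Q\chi)_zM_z\Bigr|^2\le C\|\chi\|_Q^2\mathscr V^{1/2}\le Cm^{-2H}\mathscr V^{1/2}.
\]
Lemma~\ref{lem:localvar} completes the proof.
\end{proof}

\section{Proof of the scaling limit}\label{sec:thermal}

\begin{proof}[Proof of Theorem~\ref{thm:thermal}]
We display the parameters by writing $w_{L,m}(\theta)$ and $q_{L,m}(\theta)$. Recall that $0<\theta_c<\infty$, and let $m\le1/\e$. By Lemma~\ref{lem:derivs} and Corollary~\ref{cor:criterion},
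\[
\limsup_{L\to\infty}\int_0^{\theta_c}q_{L,m}(\theta')\,\dif\theta'=2f_m(\theta_c)\le2C_0m^d.
\]
So Proposition~\ref{prop:diff} and the Cauchy--Schwarz inequality give
\begin{equation}\label{eq:wintegrated}
\limsup_{L\to\infty}\int_0^{\theta_c}w_{L,m}(\theta')\,\dif\theta'\le Cm^{-2H}|\log m|^{-1/2}.
\end{equation}

Fix $\theta<\theta_c$ and $m_0\in(0,m)$. The function $f_{L,m}$ is nonnegative and nondecreasing in $\theta$, and $\partial_mf_{L,m}=sm^{2s-1}w_{L,m}$. Therefore
\begin{align*}
(\theta_c-\theta)f_{L,m}(\theta)&\le\int_0^{\theta_c}f_{L,m}(\theta')\,\dif\theta'\\
&\le\theta_cf_{L,m_0}(\theta_c)+s\int_{m_0}^mr^{2s-1}\int_0^{\theta_c}w_{L,r}(\theta')\,\dif\theta'\,\dif r.
\end{align*}
By Proposition~\ref{prop:diff} and the bound $q\le1$, the last integrand is bounded uniformly in $L\ge1/m_0$. We may thus let $L\to\infty$, using \eqref{eq:wintegrated} and the reverse Fatou lemma. Then let $m_0\downarrow0$, so that $f_{m_0}(\theta_c)\to0$. Since $2s-2H=d$, we obtain
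\begin{equation}\label{eq:fsmall}
f_m(\theta)\le\frac C{\theta_c-\theta}\int_0^m\frac{r^{d-1}}{|\log r|^{1/2}}\,\dif r\le\frac{Cm^d}{(\theta_c-\theta)|\log m|^{1/2}}.
\end{equation}

We now return from $f$ to $w$, viewing $w$ and $\sigma^2$ as functions of $\mu$. Let $\eps\in(0,1/2]$ and $\mu'\in[(1-\eps)\mu,\mu]$. Then $\sigma^2(\mu')\le(\mu/\mu')\sigma^2(\mu)\le(1+2\eps)\sigma^2(\mu)$. So the monotonicity in Lemma~\ref{lem:derivs} gives $w(\mu)\le w(\mu')+2\eps n\sigma^2(\mu)$. Averaging over $\mu'$ and using $\partial_\mu f_{L,m}=w/2$, we get
\[
m^{2H}w_{L,m}(\theta)\le2\eps^{-1}m^{-d}f_{L,m}(\theta)+C\eps
\]
for every $\theta\ge0$. Taking $\eps=\frac12|\log m|^{-1/4}$ and using \eqref{eq:fsmall} proves \eqref{eq:mean}. Taking $\eps=\frac12$ and using Corollary~\ref{cor:criterion} proves the statement at $\theta_c$.

Finally, suppose that \eqref{eq:clt} fails for some $\theta<\theta_c$. By dominated convergence in the Fourier representation of $G$, the covariance of $\phi^m$ under $\mathbb P$ tends to \eqref{eq:limitcov} as $L\to\infty$ and then $m\downarrow0$. By this and \eqref{eq:mean}, there is a sequence of pairs $(L,m)$ along which the covariances at $x_1,\dots,x_j$ converge, $m^{2H}w\to0$, and the expectation in \eqref{eq:clt} stays away from zero. Along it, Lemma~\ref{lem:laplace} shows that for all $b_1,\dots,b_j\in\R^n$,
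\[
\log\bigl\langle\e^{\sum_ib_i\cdot\phi^m(x_i)}\bigr\rangle\longrightarrow\log\Ex\,\e^{\sum_ib_i\cdot\Phi(x_i)}\qquad\text{in }L^1.
\]
Put the environments on one probability space. Along a subsequence, the convergence holds almost surely for all rational $b_i$, and hence for all $b_i$ by convexity. The continuity theorem for Laplace transforms then shows that the Gibbs law of $(\phi^m(x_i))_{i\le j}$ almost surely converges weakly to the law of $(\Phi(x_i))_{i\le j}$. By bounded convergence, this contradicts the choice of the sequence.
\end{proof}

\section{The pinned phase}\label{sec:pinned}

\begin{proof}[Proof of Theorem~\ref{thm:pinned}]
Since $R\le1$ is supported in the unit ball, the expectation in \eqref{eq:atom} is at least $q$. By Proposition~\ref{prop:compare} and \eqref{eq:fg}, $\liminf_Lq\ge cg_m^2/\theta^2$. As $g_m\ge f_m\ge f$, this proves \eqref{eq:atom}.

To see that \eqref{eq:clt} fails, fix $\eps>0$. There are finitely many continuous functions $F_i:\R^n\to[0,1]$ with $\Ex F_i(\Phi(0))\le\eps$ such that every sufficiently small ball lies in one of the sets $\{F_i=1\}$. If \eqref{eq:clt} held for all of them, the left side of \eqref{eq:atom} would be at most $2\eps$ for small $m$. This is impossible when $\eps$ is small.

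Now let $nH<d$, so that $S(m)\le Cm^{nH-d}$. Let $K$ be a large constant and let $\theta$ be small. Choosing $m^{d-nH}=K\theta$ in the upper bound of \eqref{eq:gbounds} gives $g\le g_m\le C\theta^{d/(d-nH)}$. Choosing $m^{d-nH}=\theta/K$ in the lower bound gives
\[
g\ge g_m-C_0m^d\ge(cK-C_0)m^d.
\]
So $g(\theta)\asymp\theta^{d/(d-nH)}$ for small $\theta$. By Lemma~\ref{lem:drift}, $\theta q^*(\theta)\le2g_{L,m}(2\theta)$. Proposition~\ref{prop:compare} therefore yields $cg(\theta)^2/g(2\theta)\le f(\theta)\le g(\theta)$, and \eqref{eq:order} follows.

For \eqref{eq:flory} we project onto the first Wiener chaos. Let $\bar u(y)=\E u_{0,y}$, which is the convolution of $\rho$ with a probability measure. By \eqref{eq:DlogZ}, the projection of $\log Z(\tau_\psi W)$ has kernel $\sqrt\theta\,\bar u(y-\psi_x)$. Take $\psi=tG(\cdot,0)e_i$, where $e_i$ is a coordinate vector, and differentiate in $L^2$ at $t=0$. By \eqref{eq:hprime}, the projection of $M_0\cdot e_i$ has kernel $-\sqrt\theta\,G(x,0)\,\partial_i\bar u(y)$. Hence
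\[
w\ge\theta\|\nabla\bar u\|_{L^2}^2\sum_xG(x,0)^2\ge c\theta m^{d-4s}\|\nabla\bar u\|_{L^2}^2,
\]
where we kept only the frequencies $|k|\le m$ in Plancherel's identity. Let $\lambda=1+(2\E\langle|\phi_0|^2\rangle)^{1/2}$. At least half of the mass of $\bar u$ lies in the ball of radius $\lambda$, so $\|\bar u\|_{L^2}^2\ge c\lambda^{-n}$. Nash's inequality
\[
\|\bar u\|_{L^2}^{2+4/n}\le C\|\nabla\bar u\|_{L^2}^2\|\bar u\|_{L^1}^{4/n}
\]
then gives $\|\nabla\bar u\|_{L^2}^2\ge c\lambda^{-n-2}$. Since $\lambda^2\ge w$, we conclude that $\lambda^{n+4}\ge c\theta m^{d-4s}$. Finally, $\lambda^2\le C\,\E\langle|\phi_0|^2\rangle$ because $\E\langle|\phi_0|^2\rangle\ge\sigma^2\ge c$. This proves \eqref{eq:flory}.
\end{proof}

\section{Technical proofs}\label{sec:tech}

\subsection{Derivative computations}

\begin{proof}[Proof of Lemma~\ref{lem:derivs}]
Gaussian integration by parts in $W$ gives $\E\langle W(\rho_\phi)\rangle=\sqrt\theta\,(V-Vq)$. Hence
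\[
\partial_\theta\E\log Z=\frac{\E\langle W(\rho_\phi)\rangle}{2\sqrt\theta}-\frac V2=-\frac{Vq}2.
\]
Differentiating the density of $\mathbb P$ gives $\partial_\mu\log Z=-\frac12\sum_x(\langle|\phi_x|^2\rangle-n\sigma^2)$, so $\partial_\mu f_{L,m}=w/2$ by Lemma~\ref{lem:laplace}. Lastly, $\partial_\mu\langle(\phi,\phi)\rangle$ is $-\frac12$ times the Gibbs variance of $(\phi,\phi)$, and $\E\langle(\phi,\phi)\rangle=V(n\sigma^2+w)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:virial}]
Integration by parts in $\phi$ gives $(QM)_x=\sqrt\theta\langle\nabla\eta(x,\phi_x)\rangle$, the gradient being in the second variable. Thus
\[
Z^p\|M\|_Q^2=\sqrt\theta\sum_x\mathbb E^{\otimes2}\bigl[\phi'_x\cdot\nabla\eta(x,\phi_x)\,\sE[W,\phi]\,\sE[W,\phi']\,Z^{p-2}\bigr].
\]
Now integrate by parts in $W$, using $\E[\nabla\eta(x,y)\eta(x,y')]=\nabla R(y-y')$ and $\nabla R(0)=0$. We get
\[
\E[Z^p\|M\|_Q^2]=\theta\sum_x\E\Bigl[Z^p\bigl\langle\phi'_x\cdot\bigl(\nabla R(\phi_x-\phi'_x)+(p-2)\nabla R(\phi_x-\phi''_x)\bigr)\bigr\rangle\Bigr].
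\]
The function $\nabla R$ is odd. So exchanging $\phi$ and $\phi''$ shows that the second term vanishes. Symmetrizing the first term in $\phi$ and $\phi'$ turns it into $-\frac12(\phi_x-\phi'_x)\cdot\nabla R(\phi_x-\phi'_x)$, which is at most $C\mathbf 1\{|\phi_x-\phi'_x|\le1\}$.

Tile $\R^n$ by congruent cubes so small that $R(y-y')\ge\frac12$ whenever $y$ and $y'$ lie in the same cube. Let $\pi_i$ be the Gibbs probability that $\phi_x$ lies in the $i$th cube. Each cube is within distance $1$ of at most $C$ others, and $2\pi_i\pi_j\le\pi_i^2+\pi_j^2$. Hence
\[
\langle\mathbf 1\{|\phi_x-\phi'_x|\le1\}\rangle\le C\sum_i\pi_i^2\le2C\langle R(\phi_x-\phi'_x)\rangle.\qedhere
\]
\end{proof}

\subsection{Computations for the pure model}
For $1/L\le t\le\pi$, the number of frequencies with $|k|\le t$ is comparable to $Vt^d$. Summing over dyadic shells, we find that for $1\le r\le L$,
\begin{equation}\label{eq:shells}
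\frac1V\sum_k(|k|+1/r)^{-2s}\asymp r^{2H}.
\end{equation}

\begin{proof}[Proof of Lemma~\ref{lem:variance}]
The first claim is \eqref{eq:shells} with $r=1/m$. For the second, the same decomposition gives
\[
\mathbb E|\phi_x-\phi_0|^2\le\frac CV\sum_k\frac{\min\{1,|x|^2|k|^2\}}{(|k|+m)^{2s}}\le C\sum_{j\ge0}\frac{\min\{1,(2^jm|x|)^2\}}{(2^jm)^{2H}}.
\]
The terms with $2^jm|x|>1$ sum to at most $C|x|^{2H}$. If $H<1$, so do the remaining terms. If $H=1$, each remaining term equals $|x|^2$, and there are at most $C\log(2/(m|x|))$ of them.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:chi}]
Fix a smooth even function $\varphi$, supported in $(-\frac12,\frac12)^d$ and equal to $1$ on $[-\frac14,\frac14]^d$. Since $r\le L$, we may regard $\varphi_r=\varphi(\cdot/r)$ as a function on $\T$. Then $(\varphi_r,\varphi_r)\ge cr^d$ and $(\Delta\varphi_r,\Delta\varphi_r)\le Cr^{d-4}$. The function $K=\varphi_r*\varphi_r/(\varphi_r,\varphi_r)$ is supported in $\{|x|<r\}$. By Plancherel's identity, $V^{-1}\widehat K$ is the law of a random frequency $P$ with $\Ex(r|P|)^4\le C$.

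Let $b(k)=(|k|+1/r)^{-2s}$, and let $\chi^r$ be the product of $K$ and the inverse Fourier transform of $b$. Then $\widehat{\chi^r}(k)=\Ex\,b(k-P)$. By the triangle inequality,
\[
(1+r|P|)^{-2s}\le\frac{b(k-P)}{b(k)}\le(1+r|P|)^{2s}.
\]
Since $2s\le4$, the moment bound and Jensen's inequality give $\widehat{\chi^r}\asymp b$. The other two claims follow from \eqref{eq:shells}, because $\chi^r_0=V^{-1}\sum_k\widehat{\chi^r}(k)$ and $a+\mu\le C/b$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:second}]
This is a local nondeterminism argument in the style of \cite{Ber73}. We may assume that $\theta\le1$. Then $\e^{\theta R}\le1+2\theta R$, so
\[
\E Z^2=\mathbb E^{\otimes2}\e^{\theta\sI[\phi,\phi']}\le\sum_{N\ge0}\frac{(2\theta)^N}{N!}\sum_{\substack{x_1,\dots,x_N\\ \text{distinct}}}\mathbb E^{\otimes2}\prod_{j=1}^NR(\phi_{x_j}-\phi'_{x_j}).
\]
Let $r_j$ be the smaller of $1/m$ and $\min_{i<j}|x_j-x_i|$. The function $\chi=\chi^{r_j}(\cdot-x_j)$ vanishes at $x_1,\dots,x_{j-1}$. So, in each component, every variable of the form $\phi_{x_j}-\sum_{i<j}c_i\phi_{x_i}$ has covariance $\chi_{x_j}$ with $\sum_z(Q\chi)_z\phi_z$. By the Cauchy--Schwarz inequality, the conditional variance of a component of $\phi_{x_j}$ given $(\phi_{x_i})_{i<j}$ is at least $\chi_{x_j}^2/\|\chi\|_Q^2\ge cr_j^{2H}$.

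Fix $\phi'$ and integrate out $\phi_{x_N},\dots,\phi_{x_1}$ in turn. This bounds the last expectation by $\prod_jCr_j^{-nH}$. For fixed $x_1,\dots,x_{j-1}$, the sum of $r_j^{-nH}$ over $x_j$ is at most $Vm^{nH}+(j-1)S(m)$. Thus, for a constant $C_1$,
\[
\E Z^2\le\sum_{N\ge0}\frac{(C_1\theta)^N}{N!}\prod_{j=0}^{N-1}\bigl(Vm^{nH}+jS(m)\bigr)=\bigl(1-C_1\theta S(m)\bigr)^{-Vm^{nH}/S(m)}
\]
when $C_1\theta S(m)<1$. If $C_1\theta S(m)\le\frac12$, the logarithm of the right side is at most $2C_1\theta Vm^{nH}$.
\end{proof}

\end{document}
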